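\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{MainThm*}{Main Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\backslash}

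\title[Orthogonal periods of Eisenstein series]{Orthogonal periods of Eisenstein series on $\GL(r)$ and spherical functions on symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be an anisotropic quadratic form in $r$ variables over a number field. We prove that the period of a Borel Eisenstein series on $\GL_r$ over the orthogonal group of $Q$ is a finite sum of products of two quadratic Weyl group multiple Dirichlet series of type $A_{r-1}$. Such an identity is predicted by a conjecture of Jacquet, and Chinta and Offen proved it for the sum of three squares. The main step is local. For odd residue characteristic and every $r$, we show that the spherical Hecke module of the space of symmetric matrices is the tensor square of the spherical Whittaker module of the double cover of $\GL_r$. We also obtain an explicit formula for the spherical functions, and the Plancherel formula.
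\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a number field with ring of adeles $\A$. Let $Q$ be an anisotropic symmetric $r\times r$ matrix over $F$, and $\OO_Q$ its orthogonal group. For an Eisenstein series $E$ on $\GL_r(\A)$ induced from the Borel subgroup, consider the period
\[
\int_{\OO_Q(F)\bs\OO_Q(\A)}E(h)\,dh .
\]
If $F=\Q$ and $Q$ is positive definite, the basic example is the average over a genus of lattices $L$ of the zeta function
\[
\sum_{L_1\subset\cdots\subset L_{r-1}\subset L}\det(L_1)^{-s_1}\cdots\det(L_{r-1})^{-s_{r-1}},
\]
where $L_i$ runs through the primitive sublattices of rank $i$. For $r=2$ this is classically expressed by Dirichlet $L$-functions. For Hermitian forms the analogous period is a finite sum of Euler products in every rank (\cite{LR, Offen2}).

For quadratic forms with $r\geq3$ the answer is of another kind. Already for $r=3$ the coefficients involve class numbers, by Gauss's theorem on three squares. Jacquet (\cite{Jacquet}) conjectured that orthogonal periods on $\GL_r$ are governed by Whittaker coefficients on the double cover of $\GL_r$. For Borel Eisenstein series these coefficients are the quadratic Weyl group multiple Dirichlet series of type $A_{r-1}$, so one expects the period to be bilinear in such series. Chinta and Offen (\cite{CO1}) proved this for $r=3$, $F=\Q$ and $Q$ the identity matrix. We know of no earlier proof for any $r\geq4$. Our main result is

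\begin{MainThm*}
Let $F$, $r$ and the anisotropic $Q$ be arbitrary. Let $E(\cdot,f)$ be the Borel Eisenstein series attached to a section $f$ of the representation induced from $\xi^{-2}$, where $\xi$ is an $r$-tuple of Hecke quasi-characters, and let $S$ be a sufficiently large finite set of places. Then in a domain of absolute convergence
\[
\int_{\OO_Q(F)\bs\OO_Q(\A)}E(h,f)\,dh
=\frac{L^S(\xi)}{2^{r(|S|+1)}}\sum_{b,b'}\beta_S(b,bb')\,A_S(bb')\,Z(\xi,b)\,Z(\xi,b'),
\]
where $b$ and $b'$ run through the finite group $(F_S^\times/F_S^{\times2})^r$.
\end{MainThm*}

Here $Z(\xi,b)$ is the quadratic multiple Dirichlet series of type $A_{r-1}$ restricted to the class $b$, and $L^S(\xi)$ is its usual normalizing product of Hecke $L$-functions. The sign $\beta_S$ is a product of Hilbert symbols, and $A_S$ is a local period at the places in $S$. The precise statement is Theorem \ref{T:main}.

The difficulty is local. Let $F$ now be non-archimedean of odd residue characteristic, $K=\GL_r(\oo)$, and $X$ the space of invertible symmetric matrices over $F$. The space $\cS(K\bs X)$ of compactly supported $K$-invariant functions is a module over the spherical Hecke algebra $\cH$ of $\GL_r(F)$. Hironaka (\cite{H1}) introduced the spherical functions and the spherical transform on $X$, and computed them for $r=2$. The theory has been completed for alternating and unramified Hermitian matrices (\cite{HS, H2}) and for a large class of spherical varieties (\cite{Sak}), but that class does not contain $X$. We prove the following for every $r$.

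\medskip
\noindent{\bf Theorems \ref{T:image} and \ref{T:basic}.} {\it Let $\cM$ be the $\cH$-module spanned by the polynomials $\cW_k$ that give the values of the spherical Whittaker functions on the double cover of $\GL_r(F)$. The normalized spherical transform is an isomorphism
\[
\cS(K\bs X)\cong\cM\otimes_{\cH}\cM,
\]
and it sends the characteristic function of $X(\oo)$ to $\cW_0\otimes\cW_0$. The module $\cS(K\bs X)$ is free of rank $4^r$.}
\medskip

We also give a formula of Macdonald type for all the spherical functions (Theorem \ref{T:explicit}) and the Plancherel formula (Theorem \ref{T:Plancherel}).

The method resembles the metaplectic tensor product, which Takeda (\cite{Takeda}) constructed globally after the local work of Kable and Mezo (\cite{Kable, Mezo}). There the tensor product cannot be formed on the whole Levi subgroup. It is formed on the subgroup where the determinants are $n^{\text{th}}$ powers and then induced. Globally one sums over rational power classes, and the product formula for the Hilbert symbol makes this consistent. Our construction is for $n=2$ and the diagonal torus, and we apply it to two copies of one object instead of to different blocks. The ordinary product of two Whittaker polynomials does not inherit their action of the Weyl group. Their tensor product over the squares does, and this tensor product turns out to be the target of the spherical transform. The sum over rational square classes then splits into two multiple Dirichlet series by the product formula. No theorem of \cite{Takeda} is needed in the proofs.

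Several ideas are borrowed. The Weyl group action and the averaging that defines $\cW_k$ are due to Chinta and Gunnells (\cite{CG1, CG2}), and Chinta and Offen (\cite{CO2}) showed that the averages are Whittaker functions. Arguments with extremal dominant coefficients appear in \cite{CFG}. The passage through Iwahori-fixed vectors is Casselman's (\cite{Cas}). General formulas for spherical functions, which take the matrices of the functional equations as input, are in \cite{H2, Sak}. What is new locally is that for $X$ these matrices are the tensor square of the Chinta--Gunnells action, together with the consequences stated above. The relative trace formula attached to Jacquet's conjecture is studied in \cite{Mao, Offen1, Do}. We do not use it.

The results have two limits. At the places in $S$, which include the dyadic ones, we leave $A_S$ as a local integral. We also do not treat cusp forms, or isotropic $Q$, for which the period has to be regularized.

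\medskip
\begin{center}{\bf Notations}\end{center}

We let $G=\GL_r$, with $B$ the group of lower triangular matrices and $N$ its unipotent radical. The group $G$ acts on the variety $X$ of invertible symmetric matrices by $g\cdot x=gx\,{}^tg$. We write $d_i(x)$ for the upper left $i\times i$ minor of $x$, with $d_0=1$, and set
\[
D_i(x)=(-1)^{\lfloor i/2\rfloor}d_i(x),\qquad D(x)=(D_1(x),\dots,D_r(x)).
\]
Let $T=\mathbb{G}_m^r$. For $c\in T$ we agree that $c_0=c_{r+1}=1$. For $D\in T$, let $[D]$ be the diagonal matrix with $D([D])=D$. If $D(x)\in T$, then $x=n\cdot[D(x)]$ for a unique $n\in N$. For $b\in B$ put $c(b)=(b_{11},\,b_{11}b_{22},\dots,\det b)$, so that $D(b\cdot x)=c(b)^2D(x)$.

Elements of $Y=\Z^r$ are called weights, and for $k\in Y$ we agree that $k_0=k_{r+1}=0$. For $1\leq i<r$ let $\alpha_i$ be the $i^{\text{th}}$ standard basis vector, and put
\[
l_i(k)=k_{i-1}-2k_i+k_{i+1},\qquad w_ik=k+l_i(k)\alpha_i,\qquad
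\rho(k)=k_1+\cdots+k_{r-1}-\tfrac{r-1}{2}k_r .
\]
The $w_i$ generate the group $W\cong S_r$, which permutes the differences $k_j-k_{j-1}$. Its length function is $\ell$. The positive roots are the $\alpha_i+\cdots+\alpha_j$ with $i\leq j<r$. We write $k\leq k'$ if $k'-k$ is a sum of positive roots, possibly empty. A weight $k$ is dominant if all $l_i(k)\geq0$, and then $k\leq wk$ for all $w\in W$. The map $(l_1,\dots,l_{r-1}):Y\to\Z^{r-1}$ is onto. A dominant weight is a convex sequence, so $k_i\leq ik_r/r$. Hence only finitely many dominant weights lie above a given weight, and none is $>0$.

In Sections \ref{S:tensor} and \ref{S:local}, $F$ is a non-archimedean local field with integers $\oo$, uniformizer $\varpi$, valuation $v$ and residue field of odd order $q$. We put $a=q^{-1/2}$ and $K=G(\oo)$, and write $G,N,T,X$ also for their $F$-points. Haar measures give volume $1$ to the $\oo$-points. The quadratic Hilbert symbol is $(-,-)$, and $\eta=(-,\varpi)$. On units $\eta$ is the Legendre symbol, and $\eta(\varpi)=\eta(-1)$. Each $D\in T$ is written $D=\varpi^mu$ with $m\in Y$ and $u\in T(\oo)$. We call $m$ the weight of $D$ and put $\rho(D)=\rho(m)$.

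\section{\bf The metaplectic tensor square}\label{S:tensor}

In this section we construct the tensor product over the squares and determine its invariants under the Weyl group.

\subsection{\bf The construction}

Define a bimultiplicative form on $T$ by
\[
\beta(c,c')=\prod_{1\leq i\leq r,\ i\text{ odd}}(c_{i-1}c_{i+1},\,c_i').
\]
In the coordinates $c_i=t_1\cdots t_i$ we have $\beta(c,c')\beta(c',c)=\prod_{i\neq j}(t_i,t_j')$. This is the commutator on the diagonal torus of the double cover of \cite{KP}.

Let
\[
\cP=\C[z_1^{\pm1},\dots,z_r^{\pm1}]\supset\cA=\C[z_1^{\pm2},\dots,z_r^{\pm2}].
\]
We view $z^k$ as the function on $T$ whose value at $c$ is $\beta(c,\varpi^k)$ if $c$ has weight $k$, and $0$ otherwise. Let $\cC$ be the space of finitely supported functions on $\Lambda=T/T(\oo)^2$. It is an $\cA$-module by $(z^{2y}\varphi)(D)=\varphi(D\varpi^{-2y})$. For $f,f'\in\cP$ and $D=\varpi^mu$, put
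\begin{equation}\label{E:star}
(f\star f')(D)=\sum_{c\in T/T(\oo)}f(c)\,f'(D/c)\,\beta(c,D)\,\eta(u_r)^{r\,v(c_r)}.
\end{equation}
Replacing $c$ by $cu'$ with $u'\in T(\oo)$ multiplies the summand by $\beta(u',\varpi^mD)=1$, so the sum is well defined. Taking $c=\varpi^k$, we see that $z^k\star z^{k'}$ is supported in weight $k+k'$, where it is given by
\begin{equation}\label{E:star_monomial}
(z^k\star z^{k'})(D)=\beta(D,\varpi^{k'})\,\beta(\varpi^k,u)\,\eta(u_r)^{rk_r}.
\end{equation}

Put $\cP_1=\cP$ and $\cP_2=\cP\otimes_{\cA}\cP$. The distinct elements $z^k\otimes z^{k'}$ form a basis of $\cP_2$. We call them monomials, of weight $k+k'$. The monomials of a given weight are indexed by $k\in Y/2Y$.

\begin{Lem}\label{L:star}
The product $\star$ induces an isomorphism of $\cA$-modules $\cP_2\to\cC$. The images of the monomials are orthonormal in $L^2(T)$.
\end{Lem}
\begin{proof}
By \eqref{E:star_monomial}, $\star$ is $\cA$-bilinear. As a function of $u$, the monomial $z^k\star z^{m-k}$ is
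\[
\pm\,\beta(u,\varpi^m)\,\eta(u_r)^{rk_r}\prod_{j=1}^r\eta(u_j)^{k_{j-1}+k_{j+1}}.
\]
So we must show that the endomorphism $k\mapsto(k_{j-1}+k_{j+1}+\delta_{jr}rk_r)_j$ of $Y/2Y$ is injective. Let $k$ be in the kernel. The first $r-1$ equations give $k_2=k_4=\cdots=0$ and $k_1=k_3=\cdots$. The last one gives $k_1=0$, for either parity of $r$.
\end{proof}

From now on we identify $\cP_2$ with $\cC$.

\subsection{\bf The action of the Weyl group}

For $l\in\Z$ put
\[
j_l(z)=\begin{cases}(1-az^{-1})/(1-az)&\text{if $l$ is even},\\ 1&\text{if $l$ is odd}.\end{cases}
\]
Define an operator $\sigma_i$ on $\cP\otimes_{\cA}\Frac\cA$ by
\begin{equation}\label{E:sigma}
\sigma_i(gz^k)=w_i(g)\,z^k\,z_i^{2\lfloor l/2\rfloor}\,j_l(z_i),\qquad g\in\Frac\cA,\quad l=l_i(k).
\end{equation}

\begin{Prop}
The operators $\sigma_1,\dots,\sigma_{r-1}$ are involutions and satisfy the braid relations. Hence they define an action $w\mapsto\sigma_w$ of $W$.
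\end{Prop}
\begin{proof}
This is proven in \cite{CG1}. In the variables $x_i=az_i$, the $\sigma_i$ are the first $r-1$ generators of the action constructed there for the root system $A_r$.
\end{proof}

The action is semilinear over $\cA$, though not over $\cP$. So $W$ acts diagonally on $\cP_2\otimes_{\cA}\Frac\cA$, and we denote this action by $\sigma_w$ as well.

Fix $i$. Let $U=z_i\otimes1$ and $V=1\otimes z_i$, so that $U^2=V^2=z_i^2$. The space $\cP_2$ is the direct sum of the distinct blocks $\C[U^{\pm1},V^{\pm1}]\mu$, where $\mu=z^k\otimes z^{k'}$ is a monomial. Put
\begin{equation}\label{E:lle}
l=l_i(k),\qquad l'=l_i(k'),\qquad e=e_i(\mu)=\lfloor l/2\rfloor+\lfloor l'/2\rfloor .
\end{equation}
On the block of $\mu$ we have
\begin{equation}\label{E:block}
\sigma_i\big(g(U,V)\mu\big)=g(U^{-1},V^{-1})\,U^{2e}\,j_l(U)\,j_{l'}(V)\,\mu .
\end{equation}

\subsection{\bf The invariants}

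Put
\[
\Delta=\prod_{\alpha>0}(1-z^{2\alpha}),\qquad\Delta_q=\prod_{\alpha>0}(1-a^2z^{2\alpha}).
\]
In each product, the factors with $\alpha\neq\alpha_i$ are permuted by $w_i$. For $p=1,2$ and $\varphi\in\cP_p$, define
\[
\cM_p=\{f\in\cP_p:\ f/\Delta_q^p\text{ is $W$-invariant}\},\qquad
\Av(\varphi)=\Delta_q^p\sum_{w\in W}\sigma_w(\varphi/\Delta).
\]
Both $\cM_p$ are modules over $\cA^W$. We write $\cM=\cM_1$, and $\cW_k=\Av(z^k)$ for dominant $k$. The $\cW_k$ are the polynomials of Chinta and Gunnells. Up to normalization they are the values of the spherical Whittaker functions of the double cover (\cite{CO2}), but we shall not use this fact.

\begin{Lem}\label{L:average}
We have $\Av(\varphi)\in\cM_p$ for all $\varphi\in\cP_p$. If $k$ is dominant, then $\cW_k-z^k$ has only weights $>k$.
\end{Lem}
\begin{proof}
Let $\Sigma_w=\{\alpha>0:w^{-1}\alpha<0\}$. Then $\Delta/w\Delta=\prod_{\alpha\in\Sigma_w}(-z^{2\alpha})$. By \eqref{E:sigma}, $(1-a^2z_i^2)\sigma_iz^k$ is $z^{w_ik}$ times a linear combination of $z_i^{-1},1,z_i$. By induction on $\ell(w)$,
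\[
\prod_{\alpha\in\Sigma_w}(1-a^2z^{2\alpha})\cdot\sigma_wz^k
\]
lies in $\cP$, and its weights lie in $wk+\sum_{\alpha\in\Sigma_w}\{-\alpha,0,\alpha\}$. It follows that $\Delta\Av(\varphi)\in\cP_p$. It also follows that the term of $\Delta\cW_k$ indexed by $w$ has only weights $\geq wk+\sum_{\alpha\in\Sigma_w}\alpha$, and this is $>k$ if $w\neq1$. The term indexed by $w=1$ is $\Delta_qz^k$. So it remains to show that $\Delta$ divides $\Delta\Av(\varphi)$ in $\cP_p$.

Let $\cP_p'$ be obtained from $\cP_p$ by inverting $1-a^2z^{2\alpha}$ for all roots $\alpha$ of either sign. It is $W$-stable. Since $j_l(z_i)\equiv1$ modulo $1-z_i^2$, the operator $\sigma_i$ is the identity on $\cP_p'$ modulo $1-z_i^2$. By conjugation, the reflection $w_\alpha$ in any root $\alpha$ acts trivially modulo $1-z^{2\alpha}$. On the other hand $w_\alpha$ multiplies $\Delta\Av(\varphi)/\Delta_q^p$ by $w_\alpha\Delta/\Delta$, which is $-1$ times a power of $z^{2\alpha}$. Hence $1-z^{2\alpha}$ divides $\Delta\Av(\varphi)$ in $\cP_p'$. The elements $1-z^{2\alpha}$ with $\alpha>0$ are non-associate primes of $\cA$, and they divide none of the inverted elements. Since $\cP_p$ is free over $\cA$, the lemma follows.
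\end{proof}

Call a monomial dominant if it can be written as $z^k$, or as $z^k\otimes z^{k'}$, with $k$ and $k'$ dominant. A monomial $\mu=z^k\otimes z^{k'}$ is dominant if and only if $e_i(\mu)\geq0$ for all $i$. Indeed, we may replace $(k,k')$ by $(k-2y,k'+2y)$, where $y$ is chosen so that $l_i(y)=\lfloor l_i(k)/2\rfloor$ for all $i$.

\begin{Lem}\label{L:lowest}
Let $f\in\cM_p$, and let $m$ be minimal among the weights of $f$. Then every monomial of weight $m$ that occurs in $f$ is dominant. In particular $m$ is dominant.
\end{Lem}
\begin{proof}
We treat $p=2$. For $p=1$ one omits $V$ and $l'$. Let $\mu$ be such a monomial, fix $i$, and use the notation \eqref{E:lle}. Let $g(U,V)\mu$ be the component of $f$ in the block of $\mu$. Then $g$ has no terms of negative degree, and its part of degree $0$ is not zero. So for one of the two specializations $V=\pm U$, it becomes a polynomial in $U$ with non-zero constant term. Make this specialization and put
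\[
P(U)=\frac{g(U,V)}{n_l(U)\,n_{l'}(V)},\qquad
n_l(z)=\begin{cases}1+az&\text{if $l$ is even},\\1-a^2z^2&\text{if $l$ is odd}.\end{cases}
\]
The element $f/(1-a^2z_i^2)^2$ is fixed by $\sigma_i$. By \eqref{E:block} this gives
\[
P(U)=U^{2e}P(U^{-1}).
\]
The set of poles of $P$ in $\C^\times$ is thus stable under inversion. It is contained in $\{\pm a^{-1}\}$, so it is empty. Hence $P$ is a polynomial with non-zero constant term, and its degree is $2e$. So $e\geq0$.
\end{proof}

\begin{Lem}\label{L:basis}
Suppose that for each dominant $m$ we are given elements of $\cM_p$ that have only weights $\geq m$, and whose parts of weight $m$ form a basis of the span of the dominant monomials of weight $m$. Then all these elements together form a basis of $\cM_p$.
\end{Lem}
\begin{proof}
They are independent by triangularity. Let $f\in\cM_p$ be non-zero. By Lemma \ref{L:lowest} we can subtract a combination of the given elements so as to remove a minimal weight of $f$, introducing only larger weights. This strictly decreases the finite set of dominant weights that are $\geq$ some weight of $f$. When that set is empty, $f=0$ by Lemma \ref{L:lowest}.
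\end{proof}

\begin{Prop}\label{P:free}
The $\cA^W$-module $\cM$ is free of rank $2^r$, and $\star$ induces an isomorphism $\cM\otimes_{\cA^W}\cM\to\cM_2$.
\end{Prop}
\begin{proof}
Choose a set $Y_0$ of representatives of $Y/2Y$ on which every $l_i$ takes only the values $0$ and $1$. Each dominant monomial is uniquely $z^{2y}z^k$, or $z^{2y}z^k\otimes z^{k'}$, with $y$ dominant and $k,k'\in Y_0$. For dominant $y$, let $S_y$ be the sum of the $W$-orbit of $z^{2y}$. The $S_y$ form a basis of $\cA^W$, and $S_y-z^{2y}$ has only weights $>2y$. By Lemmas \ref{L:average} and \ref{L:basis}, the $S_y\cW_k$ form a basis of $\cM$, and the $S_y\,\cW_k\star\cW_{k'}$ form a basis of $\cM_2$.
\end{proof}

\section{\bf On the spherical functions of symmetric matrices}\label{S:local}

\subsection{\bf The spherical transform}

In the coordinates $x=n\cdot\diag(t_1,\dots,t_r)$, the additive measure on symmetric matrices is proportional to $\prod_i|t_i|^{r-i}dt_i\,dn$. Dividing by $|\det x|^{(r+1)/2}$, we see that the $G$-invariant measure on $X$ can be normalized by
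\[
\int_X\Phi(x)\,dx=\int_T\int_N\Phi(n\cdot[D])\,q^{-\rho(D)}\,dn\,dD .
\]
Let $I\subset K$ be the group of matrices that are lower triangular modulo $\varpi$. For an $I$-invariant $\Phi\in C_c^\infty(X)$, define a function on $\Lambda$ by
\begin{equation}\label{E:transform}
\widehat\Phi(D)=q^{-\rho(D)/2}\int_N\Phi(n\cdot[D])\,dn
=2^rq^{\rho(D)/2}\int_{D(x)\in D\,T(\oo)^2}\Phi(x)\,dx .
\end{equation}

The coordinates of the weights of $\widehat\Phi$ are bounded below. The functions on $\Lambda$ with this property form a torsion-free $\cA$-module. We call such a function rational if some non-zero element of $\cA$ multiplies it into $\cC$, and we then identify it with an element of $\cC\otimes_{\cA}\Frac\cA$.

Let $\cH$ be the Hecke algebra of $(G,K)$. For $y\in Y$, let $t_y$ be the diagonal matrix with $c(t_y)=\varpi^y$. Conjugation by $t_y$ has modulus $q^{2\rho(y)}$ on $N$. For $\phi\in\cH$ and $\Phi\in\cS(K\bs X)$, the Iwasawa decomposition gives
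\begin{equation}\label{E:Satake}
\widehat{\phi*\Phi}=\Big(\sum_{y\in Y}q^{-\rho(y)}\int_N\phi(nt_y)\,dn\;z^{2y}\Big)\,\widehat\Phi .
\end{equation}
The sum is the Satake transform of $\phi$. We use it to identify $\cH$ with $\cA^W$.

We recall the Jordan decomposition (\cite[\S92]{OM}). Every $K$-orbit in $X$ contains a matrix $[D]$ such that $D$ has dominant weight $m$. The numbers $m_j-m_{j-1}$ are the exponents of the elementary divisors, and we call $m$ the type of the orbit. The orbits of type $m$ are classified by the discriminants of the Jordan blocks. So there are $2^{r-\nu(m)}$ of them, where $\nu(m)$ is the number of $i$ with $l_i(m)=0$.

\begin{Lem}\label{L:leading}
Let $\Omega$ be an orbit of type $m$. Then $\widehat{\one_\Omega}$ has only weights $\geq m$. If $D$ has weight $m$, then $\widehat{\one_\Omega}(D)=q^{-\rho(m)/2}\one_\Omega([D])$.
\end{Lem}
\begin{proof}
For $x\in\Omega$ we have $v(d_i(x))\geq m_i$, with equality for $i=r$. This is the first assertion. For the second, it suffices to show that $n\in N(\oo)$ whenever $n\cdot[D]$ has type $m$. The first column of $n\cdot[D]$ consists of the $n_{j1}D_1$, and these have valuation at least $m_1$. So $n_{j1}\in\oo$. After multiplying $n$ on the left by an element of $N(\oo)$, we may assume that $n_{j1}=0$ for $j>1$. Now use induction on $r$.
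\end{proof}

\subsection{\bf The explicit formula}

Let $\delta_D\in\cC$ be the characteristic function of the class of $D$, and put $C_q=\sum_{w\in W}q^{-\ell(w)}$. In this subsection we prove

\begin{Thm}\label{T:explicit}
Let $D\in T$ have dominant weight, and let $\Omega=K\cdot[D]$. Then $\widehat{\one_\Omega}$ is rational, and
\[
\frac{\widehat{\one_\Omega}}{2^r\vol(\Omega)}
=\frac{q^{\rho(D)/2}}{C_q}\,\Delta_q\sum_{w\in W}\sigma_w\Big(\frac{\delta_D}{\Delta}\Big).
\]
\end{Thm}

This is a formula for Hironaka's spherical functions. Let $\chi$ be a quasi-character of $\Lambda$ with $|\chi(\varpi^{\alpha_i})|\leq a$ for all $i<r$. If we multiply the left hand side by $\chi$ and sum over $\Lambda$, then by \eqref{E:transform} we obtain
\[
\omega(x,\chi)=\int_K\chi(D(g\cdot x))\,q^{\rho(D(g\cdot x))/2}\,dg,\qquad x\in\Omega .
\]
The right hand side is a finite sum, given explicitly by \eqref{E:star_monomial} and \eqref{E:sigma}.

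The proof needs two lemmas in semisimple rank one. Fix $i$ and put
\[
E_i\varphi=\frac{1-a^2z_i^2}{1+a^2}\,(1+\sigma_i)\Big(\frac{\varphi}{1-z_i^2}\Big).
\]
This operator is idempotent, because the function $\gamma_i=(1-a^2z_i^2)/(1-z_i^2)$ satisfies $\gamma_i+w_i\gamma_i=1+a^2$. Call a coset of $\Z\alpha_i$ in $Y$ a string. The operator $E_i$ preserves strings. So it acts, one string at a time, on all functions on $\Lambda$ whose part on each string is the expansion at $z_i=0$ of an element of $\cC\otimes_{\C[z_i^{\pm2}]}\C(z_i^2)$.

Let $D=\varpi^mu$ with $L:=l_i(m)\geq0$, and put $\theta=D_{i-1}D_{i+1}/D_i^2$, so that $v(\theta)=L$. For a point $(y:y')\in\mathbb{P}^1(F)$ written in coprime integral coordinates, put $\lambda=y^2-\theta y'^2$. Give $\mathbb{P}^1(F)$ the $\GL_2(\oo)$-invariant measure for which each of the $q+1$ residue discs has mass $q^{-1}$. Define
\begin{equation}\label{E:R}
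R\,\delta_D=\int_{\mathbb{P}^1(F)}q^{v(\lambda)/2}\,\delta_{(D_1,\dots,\lambda D_i,\dots,D_r)} .
\end{equation}

\begin{Lem}\label{L:binary}
We have $R\,\delta_D=(1+a^2)E_i\delta_D$.
\end{Lem}
\begin{proof}
Extend $R$ linearly. It suffices to compare the two sides on a monomial $\mu=z^k\star z^{k'}$ of weight $m$. We use the notation \eqref{E:lle}, so that $l+l'=L$. Let $\tau$ be the shift $(\tau\varphi)(D)=\varphi(D\varpi^{-\alpha_i})$. Let $\varepsilon$ be multiplication by $\eta(u_{i-1}u_{i+1})$, and let $\iota=\eta(-1)$. The function $\mu$ depends on $u_i$ through a factor $\eta(u_i)^\kappa$. From \eqref{E:star_monomial} we read off that, on the block of $\mu$,
\begin{equation}\label{E:table}
\begin{array}{llll}
i\text{ odd}:&U=\tau,&V=\varepsilon\iota^{L}\tau,&\kappa=l;\\[2pt]
i\text{ even}:&U=\varepsilon\iota^{l'}\tau,&V=\iota^{l'}\tau,&\kappa=l'.
\end{array}
\end{equation}
By definition $R\mu=R_L\mu$, where
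\[
R_L=\int_{\mathbb{P}^1(F)}\eta(\lambda\varpi^{-v(\lambda)})^\kappa\,(\tau/a)^{v(\lambda)} .
\]
Put $G_t=(1-a^2\tau^2)(1-\tau^{2t})/(1-\tau^2)$. We claim that
\begin{equation}\label{E:RL}
R_L=\begin{cases}
G_t+\tau^{2t}\big(1+a(\iota\varepsilon)^\kappa\tau\big)&\text{if }L=2t+1,\\
G_t&\text{if $L=2t$ and $\kappa$ is odd},\\
G_t+\tau^{2t}(1-\varepsilon a^2)\dfrac{1+\varepsilon a\tau}{1-a\tau}&\text{if $L=2t$ and $\kappa$ is even}.
\end{cases}
\end{equation}

If $v(y)=j$ with $2j<L$, then $\lambda\in y^2(1+\varpi\oo)$. These points contribute $1$ for $j=0$, and $(1-a^2)\tau^{2j}$ for $j>0$. If $L=2t+1$, the remaining points have mass $q^{-t-1}$, and there $\lambda\in-\theta\,\oo^{\times2}$. This gives the first line.

Let $L=0$. Then $\lambda$ is a unit on $q-\varepsilon$ discs, and the sum of $\eta(\lambda)$ over these discs is $1+\sum_{y\bmod\varpi}\big(\frac{y^2-\theta}{\varpi}\big)=0$. On each of the other $1+\varepsilon$ discs, $y^2-\theta$ is uniformly distributed in $\varpi\oo$. So $R_0=0$ for odd $\kappa$, and for even $\kappa$
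\[
R_0=1-\varepsilon a^2+(1+\varepsilon)(1-a^2)\frac{a\tau}{1-a\tau}
=(1-\varepsilon a^2)\frac{1+\varepsilon a\tau}{1-a\tau}.
\]
Let $L=2t>0$. The points with $v(y)<t$ contribute $G_t+a^2\tau^{2t}$. After the substitution $y\mapsto\varpi^ty$, the other points contribute $\tau^{2t}$ times the integral $R_0$ with the disc of $(1:0)$ omitted, that is, $\tau^{2t}(R_0-a^2)$. This proves \eqref{E:RL}.

On the other side, \eqref{E:block} gives
\[
(1+a^2)E_i\mu=(1-a^2\tau^2)\,\frac{1-\tau^{2e+2}j_l(U)j_{l'}(V)}{1-\tau^2}\,\mu .
\]
Suppose $L=2t+1$. Then $e=t$, and exactly one of $l,l'$ is even. By \eqref{E:table}, the corresponding variable $U$ or $V$ equals $(\iota\varepsilon)^\kappa\tau$ in all four cases. The identity $1-z^2j_0(z)=(1-z^2)/(1-az)$ now gives the first line of \eqref{E:RL}. If $l$ and $l'$ are both odd, then $e=t-1$ and we get the second line. If both are even, then $e=t$, and $U,V$ are $\tau,\varepsilon\tau$ in some order. The third line follows from
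\[
1-\tau^2j_0(\tau)j_0(\varepsilon\tau)=\frac{(1-\varepsilon a^2)(1-\tau^2)}{(1-a\tau)(1-\varepsilon a\tau)}.\qedhere
\]
\end{proof}

Let $K_i\subset K$ be the copy of $\GL_2(\oo)$ in the rows and columns $i$ and $i+1$, and let $\mathbf{e}_i$ denote averaging over $K_i$. On $I$-invariant functions this is the same as averaging over the parahoric subgroup $K_iI$.

\begin{Lem}\label{L:Iwahori}
Let $\Phi$ be $I$-invariant, with $\widehat\Phi$ rational. Then $\widehat{\mathbf{e}_i\Phi}$ is rational and equals $E_i\widehat\Phi$.
\end{Lem}
\begin{proof}
We first prove the equality on each string. Fix the classes of $d_j(x)$ modulo $\oo^{\times2}$ for all $j\neq i$. This defines a $K_i$-stable subset of $X$. For $x$ in this subset, let $x'$ be the $2\times2$ Schur complement of the upper left block of size $i-1$ in the one of size $i+1$. Then
\[
d_i(x)=d_{i-1}(x)\,x'_{11},\qquad d_{i+1}(x)=d_{i-1}(x)\det x',
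\]
and $K_i$ acts on $x'$ in the standard way. On the support of $\Phi$ the matrix $x'$ stays in a compact set of invertible matrices, and so in finitely many orbits of $I\cap K_i$. By the second expression in \eqref{E:transform}, we may therefore replace $\Phi\,dx$ by the invariant probability measure on a single orbit of $I\cap K_i$.

The $K_i$-orbit of $x'$ contains some $\diag(x_1,x_2)$ with $v(x_1)\leq v(x_2)$. Let $D$ be the corresponding value of $D(x)$. Then $L\geq0$, and $x_2/x_1=-\theta$ by our choice of signs in $D_j$. An element of $K_i$ with first row $(y,y')$ thus multiplies $D_i$ by $\lambda=y^2-\theta y'^2$. We drop the common constant $2^rq^{\rho(D)/2}$. The transform of the measure on an $(I\cap K_i)$-orbit is then $\varphi_\Theta$, defined as $q$ times the part of the integral \eqref{E:R} over one residue disc $\Theta$. The transform of its $K_i$-average is the mean of the $\varphi_\Theta$ over all discs, which is $E_i\delta_D$ by Lemma \ref{L:binary}. So we have to show that
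\begin{equation}\label{E:disc}
E_i\varphi_\Theta=E_i\delta_D\quad\text{for every disc $\Theta$}.
\end{equation}

Suppose $\lambda$ is a unit on $\Theta$. Then $\varphi_\Theta=\delta_{D'}$, where $D'$ corresponds to $\diag(\lambda x_1,x_2/\lambda)$. This matrix lies in the same $K_i$-orbit, so Lemma \ref{L:binary} applied to $D'$ gives \eqref{E:disc}. There are at most two other discs, and they have the same $\varphi_\Theta$, as we saw in the proof of that lemma. Since $E_i$ is idempotent, \eqref{E:disc} holds on average over all discs. Hence it holds for the remaining discs too.

Now choose a non-zero $g\in\cA$ with $g\widehat\Phi\in\cC$. Replacing $g$ by $g\cdot w_ig$, we may assume that $g$ is $w_i$-invariant, so that it commutes with $E_i$. Then $g\,\widehat{\mathbf{e}_i\Phi}=E_i(g\widehat\Phi)$, and only finitely many strings occur on the right. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:explicit}]
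Let $g\in I$. Among the $i\times i$ minors in the first $i$ rows of $g$, the leading one is a unit and the others lie in $\varpi\oo$. The valuations of the diagonal entries of $[D]$ are non-decreasing. So the Cauchy--Binet formula gives $D(g\cdot[D])\in D\,T(\oo)^2$. Let $\Phi$ be the characteristic function of $I\cdot[D]$ divided by its volume. Then
\[
\widehat\Phi=2^rq^{\rho(D)/2}\delta_D,
\]
and the $K$-average of $\Phi$ is $\one_\Omega/\vol(\Omega)$.

On $I$-invariant functions, the $K$-average is $\sum_wT_w/\sum_wq^{\ell(w)}$, where $T_w$ is the product of the operators $T_i=(q+1)\mathbf{e}_i-1$ along a reduced word for $w$. Let the twisted group algebra $\Frac\cA\rtimes W$ act on $\cC\otimes_{\cA}\Frac\cA$, with $w$ acting as $\Delta_q\sigma_w\Delta_q^{-1}$. By Lemma \ref{L:Iwahori}, the transform carries $T_i$ to the element
\[
\mathcal{T}_i=q(1+w_i)\gamma_i-1
\]
of this algebra. These are the Demazure--Lusztig operators. They satisfy the braid relations and $(\mathcal{T}_i-q)(\mathcal{T}_i+1)=0$ (\cite{Lusztig}). Hence $\sum_w\mathcal{T}_w$ is divisible on the left by each $\mathcal{T}_i+1$, and so it is fixed by left multiplication by $W$. Thus it equals $(\sum_ww)\gamma$ for some $\gamma\in\Frac\cA$. The longest element $w_0$ occurs only in $\mathcal{T}_{w_0}$, and comparing its coefficients gives $\gamma=q^{\ell(w_0)}\Delta_q/\Delta$. Applying this to $\widehat\Phi$ proves the theorem.
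\end{proof}

\subsection{\bf The image of the transform}

\begin{Thm}\label{T:image}
The map $\Phi\mapsto\Delta_q\widehat\Phi$ is an isomorphism of $\cH$-modules
\[
\cS(K\bs X)\longrightarrow\cM_2\cong\cM\otimes_{\cH}\cM .
\]
Hence $\cS(K\bs X)$ is free of rank $4^r$. For each character of $\cH$, the $K$-invariant eigenfunctions on $X$ form a space of dimension $4^r$.
\end{Thm}
\begin{proof}
The map is $\cH$-linear by \eqref{E:Satake}. By Theorem \ref{T:explicit}, $\Delta_q\widehat{\one_\Omega}$ is a multiple of $\Av(\delta_D)$, so it lies in $\cM_2$ by Lemma \ref{L:average}.

Fix a dominant $m$. By Lemma \ref{L:leading}, the images of the $2^{r-\nu(m)}$ orbits of type $m$ have only weights $\geq m$, and their parts of weight $m$ are non-zero with disjoint supports. By Lemma \ref{L:lowest}, these parts lie in the span of the dominant monomials. The monomial $z^k\otimes z^{m-k}$ is dominant exactly when $l_i(k)$ is even for every $i$ with $l_i(m)=0$. So there are also $2^{r-\nu(m)}$ dominant monomials of weight $m$. By Lemma \ref{L:basis}, the images of all the orbits form a basis of $\cM_2$.

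The rest follows from Proposition \ref{P:free}, since the space of all $K$-invariant functions is dual to $\cS(K\bs X)$.
\end{proof}

The next identity is the one needed globally.

\begin{Thm}\label{T:basic}
Let $X(\oo)=X\cap K$. Then $\Delta_q\,\widehat{\one_{X(\oo)}}=\cW_0\star\cW_0$.
\end{Thm}
\begin{proof}
Both sides lie in $\cM_2$ and have only weights $\geq0$. In weight $0$ both are the constant function $1$, by Lemma \ref{L:leading}, Lemma \ref{L:average} and \eqref{E:star_monomial}. So their difference has only weights $>0$. No such weight is dominant, and the difference vanishes by Lemma \ref{L:lowest}.
\end{proof}

\subsection{\bf The Plancherel formula}

\begin{Thm}\label{T:Plancherel}
For $\Phi\in\cS(K\bs X)$ we have
\[
\int_X|\Phi(x)|^2\,dx=\frac{C_q}{r!}\,\Big\|\frac{\Delta}{\Delta_q}\,\widehat\Phi\Big\|^2_{L^2(T)} .
\]
\end{Thm}
\begin{proof}
By Lemma \ref{L:star}, the completion of a block is the $L^2$-space of the two circles $|U|=1$, $V=\pm U$. Since $|j_l|=1$ on the unit circle, \eqref{E:block} shows that $\sigma_i$ is unitary. The elements $1-a^2z^{2\alpha}$ act invertibly on $L^2$, so this unitary action extends the algebraic action on the localization $\cP_2'$. The operators $\sigma_w'=(\Delta/w\Delta)\sigma_w$ are therefore unitary. By Theorem \ref{T:explicit}, they fix the function
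\[
\Psi_\Omega:=\frac{\Delta}{\Delta_q}\widehat{\one_\Omega}
=\frac{2^rq^{\rho(D)/2}\vol(\Omega)}{C_q}\sum_w\sigma_w'\delta_D
\]
for every orbit $\Omega=K\cdot[D]$. Since $T(\oo)^2$ has volume $2^{-r}$, we get
\[
\langle\Psi_{\Omega'},\Psi_\Omega\rangle=\frac{r!\,q^{\rho(D)/2}\vol(\Omega)}{C_q}\,\Psi_{\Omega'}(D).
\]
By symmetry we may assume that the type of $\Omega$ is not strictly above that of $\Omega'$. Then by Lemma \ref{L:leading}, $\Psi_{\Omega'}(D)$ is $q^{-\rho(D)/2}$ if $\Omega=\Omega'$, and $0$ otherwise.
\end{proof}

\section{\bf The global period}

From here on $F$ is a number field and $Q\in X(F)$ is anisotropic. Its stabilizer in $G$ is $\OO_Q$. Let $\xi=(\xi_1,\dots,\xi_r)$ be a quasi-character of $T(F)\bs T(\A)$ with $|\xi_i|=|\cdot|^{s_i}$, and assume that $s_i>3/2$ for $i<r$.

Let $S$ be a finite set of places containing the archimedean and dyadic ones. We assume that the ring $\oo_S$ of $S$-integers is principal, that $Q\in G(\oo_S)$, and that $\xi$ is unramified outside $S$. We write
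\[
F_S=\prod_{v\in S}F_v,\qquad\beta_S=\prod_{v\in S}\beta_v,\qquad\xi_S=\prod_{v\in S}\xi_v,\qquad\xi^S=\prod_{v\notin S}\xi_v .
\]

\subsection{\bf The multiple Dirichlet series}

For $v\notin S$, regard $\cW_0$ as a function on $T(F_v)$ as in Section \ref{S:tensor}, and put
\[
H_v(c)=q_v^{\rho(c)/2}\,\cW_0(c),\qquad B_v(D)=q_v^{\rho(D)/2}\,(\cW_0\star\cW_0)(D).
\]
For $c\in T(F)$ let $H(c)=\prod_{v\notin S}H_v(c)$. It vanishes unless all $c_i$ lie in $\oo_S$ and $c_r$ is a unit. For $b\in T(F_S)/T(F_S)^2$ define
\[
Z(\xi,b)=\sum_{\substack{c\in T(F)/T(\oo_S)^2\\ c\in b}}H(c)\,\xi^S(c),\qquad
L^S(\xi)=\prod_{1\leq i\leq j<r}L^S\big(i-j,(\xi_i\cdots\xi_j)^2\big).
\]
The proof of Lemma \ref{L:average} shows that the coefficients of $\cW_0$ are polynomials in $a$ that do not depend on $v$. So $Z(\xi,b)$ converges absolutely in our range, as does $L^S(\xi)$.

\begin{Rmk}
For coprime $c$ and $c'$ we have, in terms of Jacobi symbols,
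\[
H(cc')=H(c)H(c')\prod_{i\text{ odd}}\Big(\frac{c_{i-1}c_{i+1}}{c_i'}\Big)\Big(\frac{c'_{i-1}c'_{i+1}}{c_i}\Big).
\]
The operators \eqref{E:sigma} preserve the parity of $\sum k_ik_{i+1}$, so $\beta(\varpi^k,\varpi^k)=1$ for every weight $k$ of $\cW_0$. Hence the values of $H$ at prime powers are the normalized coefficients of $\cW_0$. By quadratic reciprocity, the $Z(\xi,b)$ are therefore the quadratic series of type $A_{r-1}$ of \cite{CG1, CG2}, without the normalizing factor and separated into classes at $S$. For their interpretation as Whittaker coefficients of metaplectic Eisenstein series, see \cite{BBF, McN, CO2}. The first two of these assume that $-1$ is a square.
\end{Rmk}

The following is the global form of the tensor square.

\begin{Prop}\label{P:global}
For each $\gamma\in T(F_S)/T(F_S)^2$ we have
\[
\sum_{\substack{D\in T(F)/T(\oo_S)^2\\ D\in\gamma}}\xi^S(D)\prod_{v\notin S}B_v(D)
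=2^{-r|S|}\sum_{bb'=\gamma}\beta_S(b,\gamma)\,Z(\xi,b)\,Z(\xi,b').
\]
\end{Prop}
\begin{proof}
The weights of $\cW_0$ have $k_r=0$. So \eqref{E:star} gives
\[
B_v(D)=\sum_{c\in T(F_v)/T(\oo_v)}H_v(c)\,H_v(D/c)\,\beta_v(c,D).
\]
Since $\oo_S$ is principal, $T(F)/T(\oo_S)=\bigoplus_{v\notin S}T(F_v)/T(\oo_v)$. For $c,D\in T(F)$, the product formula gives $\prod_{v\notin S}\beta_v(c,D)=\beta_S(c,D)$. Hence
\[
\prod_{v\notin S}B_v(D)=\sum_{c\in T(F)/T(\oo_S)}H(c)\,H(D/c)\,\beta_S(c,D).
\]
By Dirichlet's unit theorem $T(\oo_S)^2$ has index $2^{r|S|}$ in $T(\oo_S)$. So we may sum over $c$ modulo $T(\oo_S)^2$ and divide by $2^{r|S|}$. Now sum over $D$, put $c'=D/c$, and sort $c$ and $c'$ by their classes at $S$.
\end{proof}

\subsection{\bf The period formula}

Let $f=f_S\otimes\bigotimes_{v\notin S}f_v$ be a smooth function on $G(\A)$ such that
\[
f(bg)=\xi(c(b))^{-2}f(g)\quad\text{for }b\in B(\A),
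\]
and such that $f_v=1$ on $K_v$ for $v\notin S$. The Eisenstein series
\[
E(g,f)=\sum_{\delta\in B(F)\bs G(F)}f(\delta g)
\]
converges absolutely and locally uniformly, because $s_i>1$ for $i<r$. Fix a Haar measure $dh=\prod dh_v$ on $\OO_Q(\A)$ that gives volume $1$ to $\OO_Q(\oo_v)$ for $v\notin S$.

For $\gamma\in T(F_S)$, put
\[
A_S(\gamma)=\xi_S(\gamma)\int_{\OO_Q(F_S)}f_S(g_\gamma h)\,dh
\]
if there is a $g_\gamma\in G(F_S)$ with $g_\gamma\cdot Q=[\gamma]$, and put $A_S(\gamma)=0$ otherwise. This does not depend on $g_\gamma$, and it depends on $\gamma$ only modulo $T(F_S)^2$. For $v\notin S$ define $A_v$ in the same way.

\begin{Thm}\label{T:main}
The integrals $A_S(\gamma)$ converge absolutely, and
\[
\int_{\OO_Q(F)\bs\OO_Q(\A)}E(h,f)\,dh
=\frac{L^S(\xi)}{2^{r(|S|+1)}}\sum_{b,b'\in T(F_S)/T(F_S)^2}\beta_S(b,bb')\,A_S(bb')\,Z(\xi,b)\,Z(\xi,b').
\]
\end{Thm}

We begin with the unramified computation. Let $L_v(\xi)$ be the factor of $L^S(\xi)$ at $v$.

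\begin{Lem}\label{L:unramified}
Let $v\notin S$ and $\gamma\in T(F_v)$. If $\gamma_r\notin D_r(Q)F_v^{\times2}$, then $A_v(\gamma)=0$. Otherwise
\[
A_v(\gamma)=L_v(\xi)\sum_{D\in\gamma T(F_v)^2/T(\oo_v)^2}B_v(D)\,\xi_v(D).
\]
\end{Lem}
\begin{proof}
The first assertion follows by comparing determinants. For the second, we drop $v$ from the notation. With $t$ running over the diagonal matrices, we have
\[
f(g)=\iint\one_K(ntg)\,\xi(c(t))^2\,dn\,dt,\qquad\int_{\OO_Q}\one_K(gh)\,dh=\one_{K\cdot Q}(g\cdot Q).
\]
Therefore
\[
A(\gamma)=\sum_{D\in\gamma T^2/T(\oo)^2}\xi(D)\int_N\one_{K\cdot Q}(n\cdot[D])\,dn .
\]
This also holds when $[\gamma]\notin G\cdot Q$, since both sides are then zero. Unimodular forms are classified by their determinants. So, by the assumption on $\gamma_r$, we may replace $K\cdot Q$ by $X(\oo)$. The inner integral is then $q^{\rho(D)/2}\widehat{\one_{X(\oo)}}(D)$.

Now apply Theorem \ref{T:basic}. Under the functional $\varphi\mapsto\sum_D\xi(D)q^{\rho(D)/2}\varphi(D)$, multiplication by $z^{2\alpha}$ becomes multiplication by $q^{\rho(\alpha)}\xi(\varpi^\alpha)^2$. For $\alpha=\alpha_i+\cdots+\alpha_j$ we have $\rho(\alpha)=j-i+1$. Hence $\Delta_q^{-1}$ becomes $L_v(\xi)$.
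\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Since $Q$ is anisotropic, $\OO_Q(F)\bs\OO_Q(\A)$ is compact. So the period may be unfolded with absolute convergence.

The double cosets in $B(F)\bs G(F)/\OO_Q(F)$ correspond to the $B(F)$-orbits in $G(F)\cdot Q$. By anisotropy, no minor $d_i$ vanishes on this set. So the orbits are those of the matrices $[\gamma]$ that are equivalent to $Q$ over $F$, with $\gamma\in T(F)/T(F)^2$. The stabilizer of $[\gamma]$ in $B(F)$ is $\{\pm1\}^r$. By the Hasse--Minkowski theorem, $[\gamma]$ is equivalent to $Q$ if and only if it is so at every place. Since $\xi(\gamma)=1$, we obtain
\begin{equation}\label{E:unfold}
\int_{\OO_Q(F)\bs\OO_Q(\A)}E(h,f)\,dh=2^{-r}\sum_{\gamma\in T(F)/T(F)^2}A_S(\gamma)\prod_{v\notin S}A_v(\gamma).
\end{equation}
The group $G(F)$ is dense in $G(F_S)$. So every class in $T(F_S)/T(F_S)^2$ for which $g_\gamma$ exists comes from one of these rational orbits. This proves the convergence of $A_S$.

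We insert Lemma \ref{L:unramified} into \eqref{E:unfold}, and we claim that the condition on $\gamma_r$ in the lemma can be ignored. Suppose that $A_S(\gamma)\neq0$ and that the sum in the lemma is non-zero for all $v\notin S$. Then $\gamma_r/D_r(Q)$ is a square at each place of $S$ and has even valuation elsewhere. Its square root generates an unramified extension of $F$ in which all places of $S$ split. This extension is trivial, because $\oo_S$ is principal. So the condition holds at every place.

Using once more that $\oo_S$ is principal, we combine the sum over $\gamma$ with the local sums. The right hand side of \eqref{E:unfold} becomes
\[
2^{-r}L^S(\xi)\sum_{D\in T(F)/T(\oo_S)^2}A_S(D)\,\xi^S(D)\prod_{v\notin S}B_v(D).
\]
The theorem now follows from Proposition \ref{P:global}.
\end{proof}

\begin{Rmk}
Nothing is lost by taking the inducing character to be a square. If it is non-trivial on $\{\pm1\}^r$ at some place, then all the local integrals at that place vanish, and so does the period. Otherwise it is the square of a quasi-character of $T(F)\bs T(\A)$, because $F^\times\cap\A^{\times2}=F^{\times2}$.
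\end{Rmk}

\appendix
\section{\bf On the case $r=3$}

We compare one coefficient of Theorem \ref{T:basic} with a direct count, as a check on the signs. Let $r=3$ and $x_i=az_i$. Then
\[
\cW_0=(1+x_1)(1+x_2)(1-x_1x_2),\qquad\Delta_q=(1-x_1^2)(1-x_2^2)(1-qx_1^2x_2^2).
\]
The integral $\int_N\one_{X(\oo)}(n\cdot[D])\,dn$ is the number of $N(\oo)$-orbits of matrices $x\in X(\oo)$ with $D(x)=D$. Take $D=\varpi^{(2,2,0)}u$, and put $\varepsilon_1=\eta(u_2)$ and $\varepsilon_2=\eta(u_1u_3)$.

By \eqref{E:star_monomial}, the coefficients of $\cW_0\star\cW_0$ at $1$, $x_1^2$, $x_2^2$ and $x_1^2x_2^2$ are $1$, $\varepsilon_1$, $\varepsilon_2$ and $-2(1+\varepsilon_1+\varepsilon_2)$. After division by $\Delta_q$, the theorem gives $q-1-\varepsilon_1-\varepsilon_2$ orbits.

To count directly, note that $x_{11}=\varpi^2u_1$ and $x_{12}=\varpi y$, where $y$ is determined modulo $\varpi$. Then $x_{22}=(y^2-u_2)/u_1$, and this must be a unit. We can make $x_{23}=0$. Then $x_{13}$ is determined modulo $\varpi^2$ and satisfies $x_{22}x_{13}^2\equiv u_3$. So the number of orbits is
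\[
\sum_{y\bmod\varpi,\ y^2\not\equiv u_2}\big(1+\eta(u_1u_3(y^2-u_2))\big)=q-1-\varepsilon_1-\varepsilon_2 .
\]

\begin{thebibliography}{CFG}

\bibitem[BBF]{BBF} B. Brubaker, D. Bump and S. Friedberg, \emph{Weyl group multiple Dirichlet series, Eisenstein series and crystal bases}, Ann. of Math. 173 (2011).

\bibitem[Ca]{Cas} W. Casselman, \emph{The unramified principal series of $p$-adic groups I. The spherical function}, Compositio Math. 40 (1980).

\bibitem[CFG]{CFG} G. Chinta, S. Friedberg and P. Gunnells, \emph{On the $p$-parts of quadratic Weyl group multiple Dirichlet series}, J. Reine Angew. Math. 623 (2008).

\bibitem[CG1]{CG1} G. Chinta and P. Gunnells, \emph{Weyl group multiple Dirichlet series constructed from quadratic characters}, Invent. Math. 167 (2007).

\bibitem[CG2]{CG2} G. Chinta and P. Gunnells, \emph{Constructing Weyl group multiple Dirichlet series}, J. Amer. Math. Soc. 23 (2010).

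\bibitem[CO1]{CO1} G. Chinta and O. Offen, \emph{Orthogonal period of a $GL_3(\mathbb{Z})$ Eisenstein series}, in Representation Theory, Complex Analysis, and Integral Geometry, Birkh\"auser, 2012.

\bibitem[CO2]{CO2} G. Chinta and O. Offen, \emph{A metaplectic Casselman--Shalika formula for $GL_r$}, Amer. J. Math. 135 (2013).

\bibitem[Do]{Do} V. C. Do, \emph{Le lemme fondamental m\'etaplectique de Jacquet et Mao en caract\'eristique positive}, Bull. Soc. Math. France 143 (2015).

\bibitem[H1]{H1} Y. Hironaka, \emph{Spherical functions of Hermitian and symmetric forms} I, Japan. J. Math. 14 (1988); II, Japan. J. Math. 15 (1989); III, T\^ohoku Math. J. 40 (1988).

\bibitem[H2]{H2} Y. Hironaka, \emph{Spherical functions and local densities on Hermitian forms}, J. Math. Soc. Japan 51 (1999).

\bibitem[HS]{HS} Y. Hironaka and F. Sato, \emph{Spherical functions and local densities of alternating forms}, Amer. J. Math. 110 (1988).

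\bibitem[J]{Jacquet} H. Jacquet, \emph{Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris S\'er. I Math. 312 (1991).

\bibitem[Ka]{Kable} A. Kable, \emph{The tensor product of exceptional representations on the general linear group}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[KP]{KP} D. Kazhdan and S. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).

\bibitem[LR]{LR} E. Lapid and J. Rogawski, \emph{Stabilization of periods of Eisenstein series and Bessel distributions on $GL(3)$ relative to $U(3)$}, Doc. Math. 5 (2000).

\bibitem[Lu]{Lusztig} G. Lusztig, \emph{Equivariant $K$-theory and representations of Hecke algebras}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem[Ma]{Mao} Z. Mao, \emph{A fundamental lemma for metaplectic correspondence}, J. Reine Angew. Math. 496 (1998).

\bibitem[Mc]{McN} P. McNamara, \emph{Metaplectic Whittaker functions and crystal bases}, Duke Math. J. 156 (2011).

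\bibitem[Me]{Mezo} P. Mezo, \emph{Metaplectic tensor products for irreducible representations}, Pacific J. Math. 215 (2004).

\bibitem[O1]{Offen1} O. Offen, \emph{Kloosterman--Fourier inversion for symmetric matrices}, Bull. Soc. Math. France 133 (2005).

\bibitem[O2]{Offen2} O. Offen, \emph{Stable relative Bessel distributions on $GL(n)$ over a quadratic extension}, Amer. J. Math. 129 (2007).

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to Quadratic Forms}, Springer, 1963.

\bibitem[S]{Sak} Y. Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. 135 (2013).

\bibitem[T]{Takeda} S. Takeda, \emph{Metaplectic tensor products for automorphic representations of $\widetilde{GL}(r)$}, Canad. J. Math. 68 (2016); arXiv:1303.2785.

\end{thebibliography}

\end{document}
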